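# No gap above the total rank bound: counterexamples to the Charalambous–Evans–Miller conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Charalambous, Evans and Miller asked in 1990 whether the Betti numbers of a module of codimension $c$ that is not a complete intersection must sum to at least $2^c+2^{c-1}$. We show that the answer is no over every field of characteristic different from $2$. In characteristic zero the factor $3/2$ cannot be replaced by any constant greater than $1$. We construct Artinian binomial ideals with total Betti number $(1+O(c^{-1/2}))2^c$, and non-cyclic modules of finite length with total Betti number $(1+O(c^{-1}))2^c$.

## 1. Introduction

Let $M\neq0$ be a finitely generated graded module of codimension $c$ over a polynomial ring, and write $\beta(M)=\sum_i\beta_i(M)$. We call $M$ a *complete intersection* if it is isomorphic to the quotient of the ring by a regular sequence. In that case $\beta(M)=2^c$.

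The inequality $\beta(M)\ge 2^c$ always holds. It was proved by Walker [W] in characteristic different from $2$, and by VandeBogert and Walker [VW] in characteristic $2$. These papers also characterize equality by the complete intersection property. The expected next value of $\beta(M)$ is given by a question of Charalambous, Evans and Miller [CEM]. It is Question B in the survey [BG] and Main Conjecture (2) in [BHW].

**Conjecture.** *If $M$ is not a complete intersection, then $\beta(M)\ge 2^c+2^{c-1}$.*

The bound is attained by the quotient by $(t_1^2,t_1t_2,t_2^2,t_3,\dots,t_c)$. The conjecture is known in the following cases:

- codimension $c\le4$ [CEM];
- multigraded modules of finite length [Ch, CEM];
- monomial ideals (Boocher and Seiner [BS]);
- modules of low regularity (Boocher and Wigglesworth [BW]);
- Koszul almost complete intersections (Mastroeni [M]);
- Gorenstein algebras of codimension $5$ or $6$ with pure resolutions (Boocher, Huang and Wolf [BHW]).

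It is recorded in [BHW] as open for $c\ge5$. To my knowledge, no module with $2^c<\beta(M)<\frac32\,2^c$ was previously known.

### Results

Throughout, $k$ is a field of characteristic $p\ge0$. Put

$$
\kappa_n=\begin{cases}\dbinom{2n+1}{n+1},&p=0,\\[2ex] \displaystyle\sum_{j\equiv n+1\ (\mathrm{mod}\ 2p)}\binom{2n+1}{j},&p>0,\end{cases}
\qquad\qquad \varepsilon_n=\frac{2\kappa_n}{4^n}.
$$

**Theorem A.** *Let $n\ge2$, let $P=k[x_1,y_1,\dots,x_n,y_n,z]$, and put $s=\prod_i x_iy_i$. The ideal*

$$
I_n=\bigl(x_i^2,\ \ y_i^2,\ \ x_iz,\ \ y_iz-s/x_i\ :\ 1\le i\le n\bigr)+(z^2)
$$

*has codimension $2n+1$ and $4n+1$ minimal generators, and*

$$
\beta(P/I_n)=2^{2n+1}+4\kappa_n-6 .
$$

This ideal is homogeneous when $\deg x_i=\deg y_i=1$ and $\deg z=2n-2$. Replacing $z$ by $z^{2n-2}$ gives a standard graded ideal with the same Betti numbers. For $n=20$ and $p=0$ we obtain

$$
\beta(P/I_{20})=3{,}275{,}539{,}004{,}426\ <\ 3{,}298{,}534{,}883{,}328=2^{41}+2^{40}.
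$$

Non-cyclic modules do better, and both constructions work over all Cohen–Macaulay local rings.

**Theorem B.** *Let $S$ be a standard graded polynomial ring in $c$ variables over $k$, or a Cohen–Macaulay local ring of dimension $c$ with residue field $k$. Let $m,n\ge2$.*

1. *If $c\ge2n+1$, there is a cyclic $S$-module $M$, not a complete intersection, with $\beta(M)<(1+\varepsilon_n)2^c$.*
2. *If $c\ge2m+2n$, there is a non-cyclic $S$-module $M$ with $\beta(M)\le(1+\varepsilon_m\varepsilon_n)2^c$.*

*These modules have finite length and finite projective dimension. They are graded when $S$ is a polynomial ring.*

**Corollary C.**

1. *The conjecture is false over every field of characteristic different from $2$. It fails in every codimension $c\ge36$ if $p\ne2,3$, and in every codimension $c\ge46$ if $p=3$.*
2. *If $p\neq2,3$, it fails for standard graded Artinian algebras in every codimension $c\ge41$.*
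3. *If $p=0$ and $c\ge8$, there are a graded module $M$ of finite length and a standard graded Artinian algebra $A$, both of codimension $c$ and neither a complete intersection, with*
$$
\beta(M)<\Bigl(1+\frac{64}{\pi c}\Bigr)2^c,\qquad \beta(A)<\Bigl(1+\sqrt{\frac{32}{\pi c}}\Bigr)2^c .
$$
4. *If $p=0$, the ratios $\beta(A)/2^{\operatorname{codim}A}$ of standard graded Artinian algebras are dense in $[1,\infty)$.*

### Method

The starting point is that the mapping cone of a Lefschetz element of an exterior algebra has small homology. This idea is due to Iyengar and Walker [IW]. Carlson [Ca] extended it to finite groups, and Bergh [B] to finite tensor categories and finite dimensional algebras.

Over a polynomial ring in $2n$ variables, the cone gives a free complex of total rank $2\kappa_n$ whose homology is $k$ in two adjacent degrees. Such a complex is not a resolution, so by itself it says nothing about modules of finite length.

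The new step is to attach it to the resolution of a complete intersection so that one homology group cancels the socle. What remains is a module whose total Betti number exceeds that of the complete intersection by at most the rank of the cone. This gives Theorem A. For Theorem B(2) we use a tensor product of two cones, whose homology is $k,k^2,k$. We cancel one end against the socle and the other against the generator of a single complete intersection.

The proofs use only linear algebra and standard properties of Koszul complexes.

## 2. Preliminaries

### Koszul complexes

Let $V$ be a finite set of variables. Let $\Lambda=\Lambda_V$ be the exterior algebra over $k$ on symbols $e_t$, $t\in V$. Write $\partial_t$ for contraction with the basis vector dual to $e_t$. These operators anticommute and square to zero. For a graded $k[V]$-module $M$ of finite length, the Koszul complex is

$$
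K(M)=\Lambda\otimes_kM,\qquad \lambda\otimes\xi\longmapsto\sum_{t\in V}\partial_t\lambda\otimes t\xi ,
$$

and $\beta_i(M)=\dim H_i(K(M))$.

For a finite dimensional vector space $X$ with an operator $D$ satisfying $D^2=0$, write

$$
h(X)=h(X,D)=\dim H(X)=\dim X-2\operatorname{rank}D .
$$

We use two elementary facts.

**(F1)** If $Y\subseteq X$ is $D$-stable and $\delta:H(X/Y)\to H(Y)$ is the connecting map, then $h(X)=h(Y)+h(X/Y)-2\operatorname{rank}\delta$.

**(F2)** Suppose that $X$ is graded by integer weights and $D=D_0+D_+$, where $D_0$ preserves weight and $D_+$ strictly raises it. Then $D_0^2=0$ and $h(X,D)\le h(X,D_0)$.

The first follows from the long exact homology sequence. For the second, $D_0^2$ is the weight-preserving part of $D^2$. Choose homogeneous vectors whose images under $D_0$ form a basis of $\operatorname{im}D_0$. Their images under $D$ are independent, as one sees by taking terms of lowest weight. Hence $\operatorname{rank}D\ge\operatorname{rank}D_0$.

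### The Lefschetz operator

In characteristic zero the next lemma follows from the Lefschetz property used in [IW, B]. We prove it in all characteristics using the standard Clebsch–Gordan rule for Jordan blocks.

**Lemma 1.** *Let $V=\{x_1,y_1,\dots,x_n,y_n\}$ and $w=\sum_i\partial_{x_i}\partial_{y_i}$. The kernel and cokernel of $w:\Lambda_V\to\Lambda_V$ both have dimension $\kappa_n$.*

*Proof.* We count the Jordan blocks of $w$. Write $J_i$ for a nilpotent Jordan block of size $i$, with $J_0=0$. On a tensor product we use the sum of the operators on the factors. The operators $\partial_{x_i}\partial_{y_i}$ are even and act on separate tensor factors of $\Lambda_V$, so

$$
(\Lambda_V,w)\cong(J_2\oplus J_1\oplus J_1)^{\otimes n}.
$$

We claim that

$$
J_2\otimes J_i\cong J_{i+1}\oplus J_{i-1}\quad\text{if } i\ne0\text{ in }k,\qquad J_2\otimes J_p\cong J_p\oplus J_p\quad\text{if }p>0. \tag{1}
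$$

This is clear for $i=1$. For $i\ge2$, the operator is multiplication by $X+Y$ on $k[X,Y]/(X^2,Y^i)$. Its cokernel has dimension $2$, so there are two blocks. Their sizes are determined by $(X+Y)^i=iXY^{i-1}$ and $(X+Y)^{i+1}=0$. This proves (1). In particular, when $p>0$, no block of $w$ has size greater than $p$.

Work in $\mathbb Z[q^{\pm1}]$ if $p=0$, and in $\mathbb Z[q]/(q^{2p}-1)$ if $p>0$. Put $[i]=q^{i-1}+q^{i-3}+\dots+q^{1-i}$. Then $[2][i]=[i+1]+[i-1]$. For $p>0$ we also have $q^2[p]=[p]$, whence $[2][p]=2q[p]$ and $[2]\cdot q[p]=2[p]$.

By (1) and induction on $n$, the element $(2+[2])^n$ is a sum with one term for each Jordan block of $w$. A block of size $i\ne p$ contributes $[i]$, and a block of size $p$ contributes $[p]$ or $q[p]$. In each such term the coefficients of $q^0$ and $q^1$ sum to $1$. The number of blocks is therefore the sum of these two coefficients in

$$
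(2+[2])^n=q^{-n}(1+q)^{2n}.
$$

By Pascal's rule this sum is $\kappa_n$. ∎

### Change of rings

**Lemma 2.** *Give the variables in $V$ positive degrees. Let $L$ be a graded $\mathbb Z[V]$-module that is free of finite rank over $\mathbb Z$. Let $S$ be as in Theorem B, with $c\ge|V|$. Then there is an $S$-module $L_S$ of finite length and finite projective dimension, graded in the polynomial case, such that*

$$
\sum_i\beta_i^S(L_S)\,q^i=(1+q)^{c-|V|}\sum_i\beta_i^{k[V]}(L\otimes_{\mathbb Z}k)\,q^i .
$$

*Proof.* Adjoining a variable that acts as zero multiplies the generating polynomial of the Betti numbers by $1+q$. So we may assume $|V|=c$.

Map $\mathbb Z[V]$ to $S$ by sending the variables to a system of parameters, which is a regular sequence. In the polynomial case, identify $S$ with the standard graded ring $k[V]$ and use $t\mapsto t^{\deg t}$. Put $L_S=L\otimes_{\mathbb Z[V]}S$.

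The grading gives a finite filtration of $L$ with quotients $\mathbb Z=\mathbb Z[V]/(V)$. The Koszul resolution of $\mathbb Z$ remains acyclic after tensoring with $S$. It follows that $L$ has a finite free resolution $F$, that $F\otimes_{\mathbb Z[V]}S$ resolves $L_S$, and that $L_S$ has finite length. Since $L$ is free over $\mathbb Z$, the complex $F\otimes_{\mathbb Z}k$ resolves $L\otimes_{\mathbb Z}k$. Both sets of Betti numbers are thus computed by $F\otimes_{\mathbb Z[V]}k$. ∎

## 3. Proof of Theorem A

Let $R=k[x_1,y_1,\dots,x_n,y_n]$, with homogeneous maximal ideal $\mathfrak m$. Let $\Lambda$ and $w$ be as in Lemma 1, and put

$$
C=R/(x_1^2,y_1^2,\dots,x_n^2,y_n^2).
$$

The squarefree monomials form a basis of $C$, and $s$ spans its socle.

**Step 1: the quotient as an $R$-module.** Let $B=C/(s)\oplus k\zeta$ as a vector space, with $\deg\zeta=2n-2$. Extend the $R$-module structure of $C/(s)$ by

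$$
x_i\zeta=0,\qquad y_i\zeta=s/x_i .
$$

The variables act by commuting operators, because $\mathfrak m$ kills $s/x_i$ in $C/(s)$. Note that $\mathfrak m^2\zeta=0$.

Let $z$ act on $B$ by $zf=f\zeta$ for $f\in C/(s)$, and $z\zeta=0$. This is well defined and kills $\mathfrak m^2C/(s)$. Since $\mathfrak m\zeta\subseteq\mathfrak m^2C/(s)$, the operator $z$ is $R$-linear and $z^2=0$. Thus $B$ is a $P$-module generated by $1$ and annihilated by $I_n$.

On the other hand,

$$
s=y_1(x_1z)-x_1(y_1z-s/x_1)\in I_n .
$$

So $P/I_n$ is spanned by $z$ and the squarefree monomials of $R$ other than $s$. The surjection $P/I_n\to B$ is therefore an isomorphism. In particular $I_n$ has codimension $2n+1$.

**Step 2: Betti numbers over $R$.** On $X=\Lambda\otimes(C\oplus k\zeta\oplus k\eta)$ define $D$ to be the Koszul differential on $\Lambda\otimes C$, and set

$$
D(\lambda\otimes\zeta)=\sum_i\partial_{y_i}\lambda\otimes\frac{s}{x_i}-w\lambda\otimes\eta,\qquad D(\lambda\otimes\eta)=\lambda\otimes s .
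$$

In $C$, the only variable that does not kill $s/x_i$ is $x_i$. Hence

$$
D^2(\lambda\otimes\zeta)=\sum_i\partial_{x_i}\partial_{y_i}\lambda\otimes s-w\lambda\otimes s=0,
$$

and clearly $D^2=0$ on the other summands.

Give $C$ and $\zeta$ homological degree $0$. Give $\eta$ homological degree $1$ and internal degree $2n$, and give each $e_t$ both degrees equal to $1$. Then $D$ lowers homological degree by one and preserves internal degree.

The subcomplex $\Lambda\otimes(ks\oplus k\eta)$ is acyclic, and the quotient by it is $K(B)$. So $H(X)=\operatorname{Tor}^R(B,k)$.

The complex $X$ also has the subcomplex $K(C)$. Since $C$ is a complete intersection of quadrics, $H_i(K(C))$ has dimension $\binom{2n}{i}$ and lies in internal degree $2i$. The quotient $N=X/K(C)$ is the Lefschetz cone $\Lambda\zeta\xrightarrow{-w}\Lambda\eta$. Thus

$$
H_i(N)=\ker(w|_{\Lambda^i})\,\zeta\ \oplus\ (\Lambda^{i-1}/w\Lambda^{i+1})\,\eta .
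$$

The two summands lie in internal degrees $i+2n-2$ and $i+2n-1$. By Lemma 1, $h(N)=2\kappa_n$.

Consider the connecting map $\delta:H_i(N)\to H_{i-1}(K(C))$, whose target lies in internal degree $2i-2$.

- On the first summand it can be nonzero only if $i=2n$. That summand is then zero, because $w$ is injective on $\Lambda^{2n}$.
- On the second summand it can be nonzero only if $i=2n+1$. There it is the isomorphism $\Lambda^{2n}\eta\to\Lambda^{2n}\otimes s$.

So $\delta$ has rank one, and (F1) gives

$$
\beta^R(B)=4^n+2\kappa_n-2. \tag{2}
$$

More precisely, for $0\le i\le2n$ the graded vector space $\operatorname{Tor}_i^R(B,k)$ is the sum of the following pieces.

| Internal degree | Dimension |
|---|---|
| $2i$ | $\binom{2n}{i}$ if $i<2n$, and $0$ if $i=2n$ |
| $i+2n-2$ | $\dim\ker(w:\Lambda^i\to\Lambda^{i-2})$ |
| $i+2n-1$ | $\dim\Lambda^{i-1}/w\Lambda^{i+1}$, which is $0$ if $i\le1$ |

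In particular $\beta_0^R(B)=2$ and $\beta_1^R(B)=4n$.

**Step 3: adjoining $z$.** The Koszul complex of $B$ over $P$ is the mapping cone of $z$ on its Koszul complex over $R$. Hence $\beta^P(B)=2\beta^R(B)-2r$, where $r$ is the rank of $z$ on $\operatorname{Tor}^R(B,k)$.

On $\operatorname{Tor}_0^R(B,k)$, which has basis $1,\zeta$, the rank is one. By the table, the internal degrees of $\operatorname{Tor}_1^R(B,k)$ lie in $[2,2n-1]$. For $i\ge2$, those of $\operatorname{Tor}_i^R(B,k)$ lie in $[i+2,\,i+2n-1]$. These intervals have length $2n-3$, whereas $z$ has degree $2n-2$. So $z$ acts as zero for all $i\ge1$, and $r=1$.

By (2),

$$
\beta^P(B)=2^{2n+1}+4\kappa_n-6 .
$$

The same mapping cone gives $\beta_1^P(B)=\beta_1^R(B)+\beta_0^R(B)-1=4n+1$. ∎

## 4. Cancelling at both ends

Fix $m,n\ge2$ and take the $2m+2n$ variables

$$
V=\{x_i,y_i:1\le i\le m\}\cup\{u_j,v_j:1\le j\le n\}.
$$

In this section $\Lambda=\Lambda_V$, and

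$$
w=\sum_i\partial_{x_i}\partial_{y_i},\qquad w'=\sum_j\partial_{u_j}\partial_{v_j},\qquad C=k[V]/(x_i^2,\ y_i,\ u_j^2,\ v_j^2:\text{all }i,j).
$$

The socle of $C$ is spanned by $s=\prod_ix_i\prod_ju_jv_j$, which has degree $\sigma=m+2n\ge6$.

Let $W=C\oplus ka\oplus kb$. Its basis consists of $a$, $b$ and the squarefree monomials in the $x_i,u_j,v_j$. For $t\in V$ define an operator $T_t=\mu_t+E_t$ on $W$. Here $\mu_t$ is multiplication by $t$ on $C$ and is zero on $a$ and $b$. The only nonzero values of the operators $E_t$ on basis vectors are, for all $i$ and $j$,

$$
\begin{aligned}
E_{v_j}:&\quad u_j\mapsto a,\qquad b\mapsto \frac{s}{u_j};\\
E_{y_i}:&\quad x_i\mapsto b,\qquad a\mapsto-\frac{s}{x_i},\qquad v_j\mapsto\frac{s}{x_iu_j},\qquad x_iv_j\mapsto\frac{s}{u_j},\qquad u_jv_j\mapsto\frac{s}{x_i}.
\end{aligned}
\tag{3}
$$

Every $E_t$ kills all monomials of degree at least $3$. This includes all monomials that occur as values in (3). Each $T_t$ is homogeneous of degree $\deg t$ for the grading

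$$
\deg x_i=\deg u_j=\deg v_j=1,\qquad\deg y_i=\sigma-3,\qquad\deg a=2,\qquad\deg b=\sigma-2 .
$$

Let $W_+$ be the span of all basis vectors except $1$. Each $T_t$ maps $W$ into $W_+$ and kills $s$. So it acts on

$$
M=W_+/ks .
$$

**Proposition 3.** *The operators $T_t$ commute on $M$. The resulting graded $k[V]$-module is not cyclic, and*

$$
\beta(M)\le4^{m+n}+4\kappa_m\kappa_n .
$$

*Proof.* **Step 1: commutativity.** Put $T=\sum_t\partial_t\otimes T_t$ on $\Lambda\otimes W$, so that

$$
T^2(\lambda\otimes\xi)=\sum_{t,t'}\partial_t\partial_{t'}\lambda\otimes T_tT_{t'}\xi .
$$

The terms involving only the $\mu_t$ cancel, since these operators commute. We list the terms involving at least one $E_t$.

For $\xi=1$ they give

$$
T^2(\lambda\otimes1)=-w'\lambda\otimes a-w\lambda\otimes b+\sum_{i,j}\partial_{y_i}\partial_{v_j}\lambda\otimes\frac{s}{x_iu_j}. \tag{4}
$$

For a monomial $\xi$ of degree one they cancel, by the following identities:

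- for $\xi=x_i$, we have $T_{v_j}T_{y_i}x_i=s/u_j=T_{y_i}T_{v_j}x_i$;
- for $\xi=u_j$, we have $T_{y_i}T_{v_j}u_j=T_{y_i}(u_jv_j+a)=0$;
- for $\xi=v_j$, we have $T_{x_i}T_{y_i}v_j=s/u_j=T_{y_i}T_{x_i}v_j$ and $T_{u_j}T_{y_i}v_j=s/x_i=T_{y_i}T_{u_j}v_j$.

For any other basis vector, a nonzero term consists of one arrow of (3) followed by the multiplication that produces $s$. Altogether,

$$
T^2(\lambda\otimes\xi)=g(\xi)\lambda\otimes s\qquad(\xi\in W_+), \tag{5}
$$

where $g:W_+\to\operatorname{End}_k(\Lambda)$ is the linear map with

$$
g(a)=-w,\qquad g(b)=w',\qquad g(u_jv_j)=w,\qquad g(x_iv_j)=\partial_{u_j}\partial_{y_i},
$$

and $g=0$ on all other basis vectors.

Thus $T^2=0$ on $\Lambda\otimes M$. The operators $\partial_t\partial_{t'}$, one for each unordered pair of distinct variables, are linearly independent. So the $T_t$ commute on $M$. The lowest degree of $M$ is $1$ and $\dim M_1=\sigma>1$, so $M$ is not cyclic.

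**Step 2: a complex computing $\beta(M)$.** We first check that

$$
\sum_tg(T_t\xi)\,\partial_t=0\qquad\text{for all }\xi\in W. \tag{6}
$$

For a basis vector $\xi$, the vectors $a,b,u_jv_j,x_iv_j$ can occur in $T_t\xi$ only if $\xi$ is a monomial of degree one. In those cases the sum in (6) is

$$
\begin{aligned}
\xi=x_i:&\qquad w'\partial_{y_i}+\sum_j\partial_{u_j}\partial_{y_i}\partial_{v_j}=0,\\
\xi=u_j:&\qquad (w-w)\,\partial_{v_j}=0,\\
\xi=v_j:&\qquad w\,\partial_{u_j}+\sum_i\partial_{u_j}\partial_{y_i}\partial_{x_i}=0 .
\end{aligned}
$$

Now define $D$ on $X=\Lambda\otimes(k\alpha\oplus W\oplus k\eta)$ by

$$
\begin{aligned}
D(\lambda\otimes\eta)&=\lambda\otimes s,\\
D(\lambda\otimes\xi)&=T(\lambda\otimes\xi)-g(\xi)\lambda\otimes\eta\qquad(\xi\in W_+),\\
D(\lambda\otimes1)&=T(\lambda\otimes1)+\lambda\otimes\alpha,\\
D(\lambda\otimes\alpha)&=-T^2(\lambda\otimes1).
\end{aligned}
$$

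We have $D^2=0$ on $\Lambda\otimes\eta$, since $D(\lambda\otimes s)=0$. We have $D^2=0$ on $\Lambda\otimes W_+$ by (5) and (6). Because $g$ vanishes on monomials of degree one,

$$
D\bigl(T(\lambda\otimes1)\bigr)=T^2(\lambda\otimes1)=-D(\lambda\otimes\alpha).
$$

This gives $D^2(\lambda\otimes1)=0$. It also gives $D^2(\lambda\otimes\alpha)=-D^2(T(\lambda\otimes1))=0$, since $T(\lambda\otimes1)\in\Lambda\otimes W_+$.

The subspace $X_+=\Lambda\otimes(W_+\oplus k\eta)$ is $D$-stable. The quotient $X/X_+$ is acyclic, since its differential is $\lambda\otimes1\mapsto\lambda\otimes\alpha$. Inside $X_+$, the subcomplex $\Lambda\otimes(ks\oplus k\eta)$ is acyclic, with quotient $K(M)$. By (F1),

$$
\beta(M)=h(X,D). \tag{7}
$$

**Step 3: degeneration.** We introduce auxiliary weights, different from the grading above. Give every $e_t$ weight $1$, including the $e_{y_i}$. Give each monomial of $C$ its degree. Give $\alpha,a,b,\eta$ the weights $0,2,2,4$ respectively.

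The following terms of $D$ preserve weight:

- the multiplications $\partial_t\otimes\mu_t$;
- the terms coming from $u_j\mapsto a$ and $x_i\mapsto b$ in (3);
- the term $\lambda\otimes1\mapsto\lambda\otimes\alpha$;
- all terms involving $g$;
- the terms $w'\lambda\otimes a+w\lambda\otimes b$ of $D(\lambda\otimes\alpha)$.

The remaining terms come from the other five arrows of (3), from the last sum in (4), and from $\eta\mapsto s$. Each of them raises weight by $\sigma-4>0$.

Let $D_0$ be the weight-preserving part of $D$. The subspace $Q=\Lambda\otimes\langle\alpha,a,b,\eta\rangle$ is $D_0$-stable, with

$$
\lambda\otimes\alpha\mapsto w'\lambda\otimes a+w\lambda\otimes b,\qquad
\lambda\otimes a\mapsto w\lambda\otimes\eta,\qquad
\lambda\otimes b\mapsto-w'\lambda\otimes\eta,\qquad
\lambda\otimes\eta\mapsto0 .
$$

This is the tensor product over $k$ of the cone of $w$ on $\Lambda_{\{x_i,y_i\}}$ and the cone of $w'$ on $\Lambda_{\{u_j,v_j\}}$. By Lemma 1 and the Künneth formula, $h(Q,D_0)=4\kappa_m\kappa_n$.

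The quotient $(X/Q,D_0)$ is $K(C)$. Since $C$ is a complete intersection of codimension $2m+2n$, we have $h(K(C))=4^{m+n}$. Now (7), (F2) and (F1) give

$$
\beta(M)\le h(X,D_0)\le4^{m+n}+4\kappa_m\kappa_n . \qquad ∎
$$

## 5. Proofs of Theorem B and Corollary C

**Proof of Theorem B.** The modules $B$ of Section 3 and $M$ of Section 4 are given by integer matrices on homogeneous bases. The verifications that these matrices commute are valid over $\mathbb Q$, hence over $\mathbb Z$. So Lemma 2 applies to both.

From $B=P/I_n$ we obtain a cyclic $S$-module with total Betti number

$$
2^{c-2n-1}\bigl(2^{2n+1}+4\kappa_n-6\bigr)<(1+\varepsilon_n)2^c .
$$

Its first Betti number is $(4n+1)+(c-2n-1)=c+2n>c$, so it is not a complete intersection.

From $M$ we obtain a module with $\beta_0>1$ and total Betti number at most

$$
2^{c-2m-2n}\bigl(4^{m+n}+4\kappa_m\kappa_n\bigr)=(1+\varepsilon_m\varepsilon_n)2^c . \qquad ∎
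$$

**Proof of Corollary C.** (1) If $p=0$ or $p\ge7$, then $\kappa_9=\binom{19}{10}=92378$. If $p=5$, then $\kappa_9=92379$. In all these cases $\varepsilon_9=\kappa_9/2^{17}<0.705$, so $\varepsilon_9^2<\frac12$. Apply Theorem B(2) with $m=n=9$.

If $p=3$, then

$$
\begin{aligned}
\kappa_{11}&=\tbinom{23}{0}+\tbinom{23}{6}+\tbinom{23}{12}+\tbinom{23}{18}=1{,}486{,}675,\\
\kappa_{12}&=\tbinom{25}{1}+\tbinom{25}{7}+\tbinom{25}{13}+\tbinom{25}{19}+\tbinom{25}{25}=5{,}858{,}126 .
\end{aligned}
$$

Hence $\varepsilon_{11}<0.709$ and $\varepsilon_{12}<0.699$, so $\varepsilon_{11}\varepsilon_{12}<\frac12$. Apply Theorem B(2) with $(m,n)=(11,12)$.

(2) The values of $\kappa_{20}$ are as follows.

| Characteristic | Indices $j$ in $\sum\binom{41}{j}$ | $\kappa_{20}$ |
|---|---|---|
| $0$ or $p\ge11$ | $21$ | $269{,}128{,}937{,}220$ |
| $7$ | $7,21,35$ | $269{,}155{,}915{,}548$ |
| $5$ | $1,11,21,31,41$ | $273{,}409{,}498{,}638$ |

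Each is less than $2^{38}=274{,}877{,}906{,}944$, so $\varepsilon_{20}<\frac12$. Apply Theorem B(1).

(3) In characteristic zero, the standard estimate $\binom{2r}{r}<4^r/\sqrt{\pi r}$ gives

$$
\varepsilon_n=4^{-n}\binom{2n+2}{n+1}<\frac4{\sqrt{\pi(n+1)}} .
$$

Use Theorem B(2) with $m=n=\lfloor c/4\rfloor$, for which $n+1>c/4$. Use Theorem B(1) with $n=\lfloor(c-1)/2\rfloor$, for which $n+1\ge c/2$.

(4) Let $A_n$ be the standard graded version of $P/I_n$. Its ratio $\rho_n=\beta(A_n)/2^{2n+1}$ satisfies $1<\rho_n<1+\varepsilon_n$, so $\rho_n\to1$. Under tensor products over $k$, codimensions add and total Betti numbers multiply. Hence $A_n^{\otimes j}$ has ratio $\rho_n^{\,j}$. Since $\log\rho_n>0$ tends to zero, these ratios are dense in $[1,\infty)$. ∎

## 6. What remains open

In characteristic $2$, Lemma 1 gives $\varepsilon_n=1+2^{-n}$, so our bounds yield no counterexample. This agrees with VandeBogert's theorem [V] that, over a regular local ring of characteristic $2$ and dimension $c$, every finite free complex with nonzero homology of finite length has rank at least $2^c$.

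Our results do not decide the conjecture in characteristic $2$, for cyclic modules in characteristic $3$, for Gorenstein algebras, or in codimensions $5\le c\le35$. We do not claim that the rates in Corollary C(3) are optimal.

## References

[B] P. A. Bergh, *Homology of complexes over finite tensor categories*, arXiv preprint, January 2023.

[BG] A. Boocher and E. Grifo, *Lower bounds on Betti numbers*, arXiv:2108.05871.

[BHW] A. Boocher, N. Huang and H. Wolf, *Arithmetic in the Boij–Söderberg cone*, arXiv:2512.24320.

[BS] A. Boocher and J. Seiner, *Lower bounds for Betti numbers of monomial ideals*, arXiv:1706.09866.

[BW] A. Boocher and D. Wigglesworth, *Large lower bounds for the Betti numbers of graded modules with low regularity*, arXiv:1903.12503.

[Ca] J. F. Carlson, *The ranks of homology of complexes of projective modules over finite groups*, Proc. Amer. Math. Soc.

[Ch] H. Charalambous, *Betti numbers of multigraded modules*, J. Algebra 137 (1991), 491–500.

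[CEM] H. Charalambous, E. G. Evans and M. Miller, *Betti numbers for modules of finite length*, Proc. Amer. Math. Soc. 109 (1990), 63–70.

[IW] S. B. Iyengar and M. E. Walker, *Examples of finite free complexes of small rank and small homology*, Acta Math. 221 (2018), 143–158.

[M] M. Mastroeni, *Koszul almost complete intersections*, J. Algebra 501 (2018).

[V] K. VandeBogert, *Carlsson's conjecture and the generalized total rank conjecture in characteristic two*, arXiv:2607.22844.

[VW] K. VandeBogert and M. E. Walker, *The total rank conjecture in characteristic two*, Duke Math. J. 174 (2025).

[W] M. E. Walker, *Total Betti numbers of modules of finite projective dimension*, Ann. of Math. 186 (2017), 641–646.
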